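# Mori chambers and interpolation for blow-ups of projective space at any number of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the blow-up of $\mathbb P^n$ at $s$ very general points. For all $n\ge3$ and $s\ge n+1$ we determine the birational geometry of $X$ in the half-space of classes $dH-\sum m_iE_i$ with $\sum m_i<(n+1)d$. There the movable cone is tiled by the nef cones of smooth small modifications, the walls are explicit, and every wall-crossing is a standard flip. We deduce a closed formula for the dimension of every movable linear system in this half-space. In particular, we prove the Brambilla–Dumitrescu–Postinghel conjecture on eight points in $\mathbb P^4$, and we solve the interpolation problem for nine points in $\mathbb P^5$.

## 1. Introduction

We work over $\mathbb C$, with $n\ge3$ and $s\ge n+1$. Let $X=X^n_s$ be the blow-up of $\mathbb P^n$ at $s$ very general points, with canonical class $K$. We write divisor and curve classes as
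$$D=dH-\sum m_iE_i,\qquad c=\delta h-\sum\mu_ie_i,\qquad D\cdot c=d\delta-\sum m_i\mu_i .$$
The Dolgachev–Mukai form is given by $\langle D,D\rangle=(n-1)d^2-\sum m_i^2$. It identifies $h$ with $H/(n-1)$ and $e_i$ with $E_i$.

The Weyl group $W$ is generated by the permutations of the indices and the Cremona reflections $\mathrm{Cr}_\Gamma$ in the roots $H-\sum_{i\in\Gamma}E_i$, where $|\Gamma|=n+1$. It fixes $K$ and preserves
$$\operatorname{adeg}D=\frac{\langle D,-K\rangle}{n-1}=(n+1)d-\sum m_i .$$
The elements of $WE_1$ are the *Weyl divisors*. The half-space $\operatorname{adeg}>0$ is the *$K$-negative half-space*.

Call $D$ *reduced* if $0\le m_i\le d$ for all $i$ and $\sum_\Gamma m_i\le(n-1)d$ for all $\Gamma$. Put
$$\mathcal M=W\cdot\{D\in N^1(X)_{\mathbb R}\text{ reduced},\ \operatorname{adeg}D>0\}.$$
Let $\Omega$ be the interior of $\mathcal M$. Let $\mathcal E$ be the convex cone generated by $\mathcal M$ and the Weyl divisors.

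For $1\le r\le n-1$ and $|I|=r+1$, the class $c_I=rh-\sum_Ie_i$ sweeps out the linear span $L_I$ of the points indexed by $I$. Put
$$\mathcal W_r=\{c\in Wc_I:\ H\cdot c>0\}.$$
These are the curve classes attached to Weyl $r$-planes in [BDPS2]. We use only the classes. The hyperplanes $c^\perp$ with $c\in\mathcal W_r$ and $r\le n-2$ are the *walls*. The components of their complement in $\Omega$ are the *chambers*.

With the convention $\binom an=0$ for $a<n$, the *Weyl expected dimension* of [BDP2, BDPS2] is
$$\operatorname{wdim}D=\binom{n+d}{n}-\sum_i\binom{n+m_i-1}{n}+\sum_{r=1}^{n-1}(-1)^{r+1}\sum_{c\in\mathcal W_r}\binom{n-r-1-D\cdot c}{n}.$$

### Previous results

For surfaces, the $K$-negative half-space is understood by work of Nagata and Harbourne; see [Ha]. In higher dimension, $X$ is a Mori dream space exactly when $s(n-1)<(n+1)^2$ [Mu, CT]. In that range its chambers and its cones $\mathcal D_k$ of divisors ample in codimension $k$ are known [Mu, CCF, BDPS1].

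Brambilla, Dumitrescu, Postinghel and Santana Sánchez asked whether this picture persists in the $K$-negative half-space for all $n$ and $s$ ([BDPS2, Question 7.9]; see also the introduction of [ACKM]). Stenger and Xie treated $X^3_8$ [SX]. Araujo, Castravet, Kaur and Martinelli recently treated $s=n+4$ by Gale duality with a surface [ACKM]. That method is specific to $s=n+4$.

For the interpolation problem, $h^0(D)$ was known in the following ranges with unbounded multiplicities:

- for $s\le n+3$ [BDP1, LPS];
- for $\sum m_i\le nd+b$, with a constant $b\le n$ [BDP1];
- in $\mathbb P^3$, for eight general points or for general points of an elliptic quartic [DL].

The equality $h^0=\operatorname{wdim}$ on $X^4_8$ is Conjecture 1 of [BDP2]. The same equality for $s=n+4$ is posed as a question in [BDPS2].

### New results

A *standard flip of dimension $r$* blows up a $\mathbb P^r$ with normal bundle $\mathcal O(-1)^{n-r}$ and contracts the exceptional divisor onto $\mathbb P^{n-r-1}$.

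**Theorem A.** *Let $n\ge3$ and $s\ge n+1$.*

1. *We have $\overline{\mathrm{Mov}}(X)\cap\{\operatorname{adeg}>0\}=\mathcal M$. Every extremal ray of $\overline{\mathrm{Eff}}(X)$ with $\operatorname{adeg}>0$ is spanned by a Weyl divisor.*
2. *The walls are locally finite on $\mathcal M$. Each chamber $\mathcal C$ equals $\mathrm{Amp}(Y_{\mathcal C})\cap\{\operatorname{adeg}>0\}$ for a smooth projective small modification $Y_{\mathcal C}$ of $X$. Crossing the wall of $c\in\mathcal W_r$ from the side $D\cdot c>0$ is a standard flip of a single $\mathbb P^r$, whose lines have class $c$.*
3. *Every integral $D\in\mathcal M\cap\overline{\mathcal C}$ is semiample on $Y_{\mathcal C}$, and $H^i(Y_{\mathcal C},D)=0$ for $i>0$.*
4. *For rational $D\in\mathcal M$, the stable base locus of $D$ on $X$ has dimension $\max\{r: D\cdot c<0\text{ for some }c\in\mathcal W_r\}$. It is empty if there is no such $r$. Hence, for $1\le k\le n-1$,*
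$$\mathcal D_k\cap\{\operatorname{adeg}>0\}=\{D\in\mathcal M:\ D\cdot c\ge0\text{ for all }c\in\mathcal W_r,\ r\ge n-k\}.$$

**Theorem B.** *For every integral $D\in\mathcal E$, the sum defining $\operatorname{wdim}D$ is finite and*
$$h^0(X,D)=\operatorname{wdim}D .$$
*In particular, this holds for every reduced $D$ with $\sum m_i<(n+1)d$. If $s(n-1)\le(n+1)^2$, which includes $X^4_8$ and $X^5_9$, it holds for every effective $D$.*

The bound is close to optimal. On $X^3_9$ the reduced class $4H-2\sum E_i$ has $\sum m_i=(n+1)d+2$ and is effective, but its Weyl expected dimension is $-1$.

The first corollary is the Fröberg–Iarrobino conjecture in the $K$-negative range. The second answers a question raised in [BDPS1, §3].

**Corollary C.** *Let $n\ge3$, $s\ge n+5$ and $sm<(n+1)d$. The space of forms of degree $d$ with multiplicity at least $m$ at $s$ general points of $\mathbb P^n$ has dimension*
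$$\sum_j(-1)^j\binom sj\binom{n+d-j(d-m+1)}{n}.$$

**Corollary D.** *On $X^5_9$ the cone $\mathcal D_3$ is rational polyhedral, while $\mathcal D_1$ and $\mathcal D_2$ are not polyhedral.*

Apart from the last sentence of Theorem B, we make no claim about linear systems whose nonzero moving part has $\operatorname{adeg}\le0$. For $n=2$ these are the subject of the SHGH conjecture.

### Method

The idea of realising $X$ as a moduli space and varying the stability condition is due to Bauer and Mukai [Mu], and is also the basis of [CCF, ACKM]. Those works use sheaves of rank two on a Gale dual curve or surface.

We instead specialise the points to an elliptic normal curve lying on a rational normal scroll. The blow-up of $\mathbb P^n$ is then a moduli space of sheaves of rank $n-1$ on the blown-up scroll, for any number of points. The model attached to $D$ is the moduli space for the polarisation obtained by restricting $D$. A Noether-type inequality classifies the walls. The resulting flips are rigid, so they deform to very general points.

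**Convention.** "Very general" will mean that the affine coordinates of the points are algebraically independent over $\mathbb Q$. Any two such configurations are conjugate under $\mathrm{Aut}(\mathbb C)$. Each $w\in W$ is induced by a small modification between the blow-ups of two such configurations [DO]. So $h^0$, the classes of prime divisors, and the collection of ample cones of small modifications are independent of the configuration and $W$-invariant.

## 2. Lattice lemmas

Suppose $0\le x_i\le1$ and $\sum x_i\le n+1$. Let $y_i$ be real numbers, at least $n+1$ of them nonnegative, and let $\Gamma$ index the $n+1$ largest. Then
$$\sum_i y_ix_i\le\sum_{\Gamma}y_i .\tag{1}$$
Indeed, with $\tau=\min_\Gamma y_i$, the difference equals
$$\sum_\Gamma(y_i-\tau)(1-x_i)+\sum_{i\notin\Gamma}(\tau-y_i)x_i+\tau\Big(n+1-\sum x_i\Big).$$
In particular, (1) is strict if $y\ne0$ and all the inequalities on $x$ are strict.

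Let $\mathcal P=\{\langle D,D\rangle>0,\ d>0\}$ and $\mathcal U=\{D: D-bK\in\mathcal P\text{ for some }b>0\}$. The set $\mathcal U$ is open and convex. It contains every $D\in\overline{\mathcal P}$ with $\operatorname{adeg}D>0$.

**Lemma 1.**

(a) *Fix the $W$-orbit of an integral curve class, a compact subset of $\mathcal U$, and $N>0$. Only finitely many $c$ in the orbit satisfy $|D\cdot c|\le N$ for some $D$ in the subset.*

(b) *$\mathcal M$ is the set of $D\in\mathcal U$ with $\operatorname{adeg}D>0$ that are nonnegative on $We_1\cup W(h-e_1)$. It is convex, and closed in $\{\operatorname{adeg}>0\}$.*

(c) *$\Omega$ consists of the $W$-translates of the reduced classes with $\operatorname{adeg}>0$ and $0<m_i<d$ for all $i$. Every $D\in\Omega$ lies in $\mathcal P$ and satisfies $0<m_i<d$.*

*Proof.* (a) Both $K\cdot c$ and $\langle c,c\rangle$ are constant on the orbit. For $A=D-bK\in\mathcal P$, the quadratic form $2(A\cdot c)^2/\langle A,A\rangle-\langle c,c\rangle$ is positive definite. So the classes $c$ in question form a bounded subset of a lattice.

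(b), (c) Let $D$ be reduced, with $\operatorname{adeg}D>0$ and $m_1\ge\dots\ge m_s$. Inequality (1) with $y_i=m_i$ and $x_i=m_i/d$ gives $D\in\overline{\mathcal P}$. It gives $D\in\mathcal P$ if $0<m_i<d$ for all $i$.

The class $D$ pairs nonnegatively with the simple roots $H-E_1-\dots-E_{n+1}$ and $E_i-E_{i+1}$. Hence $wD-D$ is a nonnegative combination of these roots for every $w\in W$ [Kac, Proposition 3.12]. The simple roots are nonnegative on $e_s$ and on $h-e_1$. So the minima of $D$ on $We_1$ and on $W(h-e_1)$ are $m_s$ and $d-m_1$. This proves one inclusion in (b).

Conversely, a class satisfying the conditions in (b) is nonnegative on $Wh$. By (a), it has a translate with minimal $d$, and this translate is reduced. Convexity follows, and so does closedness, since $\mathcal M\subset\overline{\mathcal P}$. By (a), the interior is given by the strict inequalities, which proves (c). ∎

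We record two consequences. If $D\in\mathcal M$, then $D-\varepsilon K\in\Omega$ for small $\varepsilon>0$. If $D\in\Omega$, then $D-\varepsilon E_{s+1}$ lies in the cone $\Omega$ for $s+1$ points. We call the second operation *adding a point*.

**Lemma 2.** *$\overline{\mathcal E}$ is the closed cone generated by the Weyl divisors.*

*Proof.* The Weyl divisors are effective, so their dual cone has nonempty interior. It therefore suffices to show that an integral class $c$ which is nonnegative on all Weyl divisors is nonnegative on $\mathcal M$.

All translates of $c$ have $\mu_i\ge0$. They also have $\delta\ge0$, because $H$ is a sum of Weyl divisors. A translate with minimal $\delta$ satisfies $\delta\ge\sum_\Gamma\mu_i$ for all $\Gamma$. By (1), it is nonnegative on the $W$-invariant cone $\mathcal M$. ∎

We now enlarge the lattice $(\operatorname{Pic}X,\langle\,,\rangle)$ to $\Lambda=\operatorname{Pic}X\oplus\mathbb Zf$, with $f^2=f\cdot E_i=0$ and $f\cdot H=1$. Put
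$$\eta=(n-1)f-H,\qquad C=2H-(n-3)f-\sum E_i .$$
Then $\eta\perp\operatorname{Pic}X$, $\eta^2=1-n$ and $C\cdot\eta=n-3$. For $D\in\operatorname{Pic}X$ we have $C\cdot D=\operatorname{adeg}D$. The group $W$ acts on $\Lambda$ by the same reflections, and it fixes $\eta$ and $C$.

Write elements of $\Lambda$ as
$$R=rf+tH-\sum\mu_iE_i .$$
The numbers $r=-\eta\cdot R$ and
$$\sigma:=\sum\mu_i-(n+1)t=2r-C\cdot R$$
are $W$-invariant. The functional $D\mapsto D\cdot R$ is the curve class
$$c(R)=(r+(n-1)t)h-\sum\mu_ie_i,$$
and $c(R)=0$ exactly when $R\in\mathbb Z\eta$. Each $c\in Wc_I$ has a unique lift $R$ in the orbit of $rf-\sum_IE_i$. This lift has $\sigma=-R^2=r+1$, and $c\in\mathcal W_r$ if and only if $t\ge0$.

The reflection $\mathrm{Cr}_\Gamma$ subtracts $a=\sum_\Gamma\mu_i-r-(n-1)t$ from $t$ and from each $\mu_i$ with $i\in\Gamma$. Put $t'=t-a$. Put $\nu_i=\mu_i-t$ for $i\in\Gamma$, and $\nu_i=\mu_i$ otherwise. Direct expansion gives $\sum\nu_i=\sigma$ and $-R^2=\sum\nu_i^2-2tt'$. Since $\nu_i^2\ge\nu_i$,
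$$-R^2\le\sigma\quad\Longrightarrow\quad tt'\ge0 .\tag{2}$$
If moreover $t=0$, then $\sum\mu_i^2\le\sum\mu_i$, so every $\mu_i$ is $0$ or $1$.

**Lemma 3 (descent).** *Let $D\in\Omega$ and $R\in\Lambda\setminus\mathbb Z\eta$, with $D\cdot R=0$ and $-R^2\le\sigma$. Then $-R^2=\sigma$ and $0<r<\sigma$. If $t\ge0$, then all $\mu_i\ge0$, and $R$ is $W$-equivalent to $rf-\sum_IE_i$ with $|I|=\sigma$.*

*Proof.* We have $\mu\ne0$, since otherwise $D\cdot R=0$ forces $c(R)=0$. Add $n+1$ points, at which $\mu_i=0$, and let $\Gamma$ index the $n+1$ largest $\mu_i$. The strict form of (1) gives
$$r+(n-1)t=\sum\mu_im_i/d<\sum_\Gamma\mu_i .$$
So some reflection lowers $t$. The same argument for $-R$ shows that some reflection raises $t$.

By (2), no reflection makes $t$ jump over $0$. Transforming $D$ and $R$ together and repeating, we therefore reach $t=0$ monotonically. At that point $R=rf-\sum_IE_i$, with $|I|=\sigma=-R^2$ and $I\ne\emptyset$. Hence $r=\sum_Im_i/d$ lies strictly between $0$ and $\sigma$.

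If initially $t\ge0$, each step strictly lowers the $\mu_i$ with $i\in\Gamma$, and all final values are nonnegative. So the initial $\mu_i$ were nonnegative, and the added points were never used. ∎

**Corollary 4.** *Let $1\le r\le n-1$ and $|I|=r+1$.*

(a) *A class $c\in Wc_I$ has all $\mu_i\ge0$ if $c\in\mathcal W_r$, and all $\mu_i\le0$ otherwise.*

(b) *$\mathrm{Cr}_\Gamma$ permutes $\mathcal W_r\setminus\{c_J:J\subset\Gamma\}$.*

*Proof.* (a) For $r=n-1$ the orbit is $We_1$, and the claim holds because Weyl divisors are prime. For $r\le n-2$, the hyperplane $c_I^\perp$ meets $\Omega$: take $m_i=rd/(r+1)$ on $I$, and the other $m_i$ small. Hence $c^\perp$ meets $\Omega$. Apply Lemma 3 to the lift $R$ if $t\ge0$. Otherwise apply it to $\eta-R$, which has $\sigma=-(\eta-R)^2=n-r$.

(b) By (2), $t\ge0>t'$ forces $t=0$. Then $c=c_J$ for some $J$, and $t'=r-|J\cap\Gamma|$ is negative exactly when $J\subset\Gamma$. ∎

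## 3. Sheaves on a blown-up scroll

Let $S_0\subset\mathbb P^n$ be a rational normal scroll of degree $n-1$, isomorphic to $\mathbb F_0$ or $\mathbb F_1$. A smooth anticanonical curve $C\subset S_0$ is an elliptic normal curve of degree $n+1$. Choose very general points $p_1,\dots,p_s$ of $C$. Let $S\subset X_0$ be the blow-ups of $S_0\subset\mathbb P^n$ at these points.

Then $\operatorname{Pic}S=\Lambda$, where $f$ is the class of the ruling. The class $C=-K_S$ is that of the strict transform of the curve $C$.

**Lemma 5.** *Every $D\in\Omega$ is ample on $S$.*

*Proof.* The convex set $\Omega$ contains ample classes, and $D^2>0$ on it. If the claim fails, some $D\in\Omega$ is nef and has $D\cdot R=0$ for an irreducible curve $R$ with $R^2<0$. Since $D\cdot C>0$, we have $R\ne C$. By adjunction, $R$ is a $(-1)$-curve or a $(-2)$-curve. Also $\mu(R)\ne0$, since otherwise $D\cdot R=d\,H\cdot R>0$.

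A $(-2)$-curve is disjoint from $C$. This gives a nontrivial relation among the $p_i$ in $\operatorname{Pic}C$ modulo the image of $\operatorname{Pic}S_0$, contrary to their choice.

A $(-1)$-curve has $\sigma=2r-1\ne0$. So Lemma 3 applies to $R$ or to $-R$, and gives an integer strictly between $0$ and $1$. ∎

For rational $D\in\Omega$, let $\mathcal A_D$ be the category of $D$-Gieseker semistable torsion-free sheaves $F$ on $S$ with $D\cdot c_1(F)=\chi(F)=0$. It is abelian of finite length, and its simple objects are the stable sheaves.

Since $D\cdot K_S<0$, Serre duality shows that $\operatorname{Ext}^2$ vanishes between slope-semistable sheaves of degree $0$. In particular, such sheaves have $H^2=0$. It follows that $\mathcal A_D$ consists exactly of the slope-semistable sheaves of degree $0$ with $H^*(F)=0$. Indeed, a section would destabilise $F$. Conversely, if $H^0(F)=0$, every subsheaf of degree $0$ has $\chi\le0$.

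Put $R(F)=-c_1(F)$, and write $r(F)$ and $\sigma(F)$ for its invariants. If $\chi(F)=\chi(F')=0$ and the ranks are $\rho,\rho'$, Riemann–Roch gives
$$\chi(F,F')=-\rho\rho'+\rho'\,C\cdot R(F)-R(F)\cdot R(F').\tag{3}$$

Let $v$ be the class with rank $n-1$, $R=\eta$ and $\chi=0$. Let $M(D)$ be the projective moduli space of $D$-Gieseker semistable sheaves of class $v$. If $\chi(F)=0$ and $\operatorname{rk}F=r(F)=r$, then (3) gives
$$\chi(v,F)=-r,\qquad\chi(F,F)=-R(F)^2-r(\sigma(F)-r).\tag{4}$$
In particular, $\chi(v,v)=1-n$.

We need one auxiliary bundle. The line bundle $\mathcal O(-\eta)$ has degree $0$, with $h^0=h^2=0$ and $h^1=n-3$. Let
$$0\to\mathcal O(-\eta)\to G\to\mathcal O^{n-3}\to0$$
be the universal extension. Then $H^*(G)=0$, so $G\in\mathcal A_D$ for every $D$.

The object $G$ is simple. To see this, let $G'$ be a nonzero proper subobject. If $G'$ contains $\mathcal O(-\eta)$, then $G/G'$ has sections. Otherwise $G'$ is a locally free subsheaf of $\mathcal O^{n-3}$ of degree $0$, so it is trivial and has sections. Both are impossible in $\mathcal A_D$.

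By (3), every $F\in\mathcal A_D$ satisfies
$$\chi(G,F)=r(F)-\operatorname{rk}F.\tag{5}$$

**Lemma 6.** *Let $D\in\Omega$ be rational.*

(a) *If $F\in\mathcal A_D$ has $\operatorname{rk}F=r(F)\le n-2$ and $\sigma(F)=r(F)+1$, then $F$ is simple.*

(b) *If $V\in\mathcal A_D$ has class $v$ and is not simple, then it has exactly two Jordan–Hölder factors. There are two possibilities.*

- *The factors are $G$ and the ideal sheaf $I_y$ of a point.*
- *The factors are $F_1,F_2$, of ranks $r$ and $n-1-r$, where $R(F_1)$ is the lift of a class $c\in\mathcal W_r$ with $D\cdot c=0$. In this case $\operatorname{Ext}^1(F_i,F_i)=0$, $\dim\operatorname{Ext}^1(F_2,F_1)=r+1$ and $\dim\operatorname{Ext}^1(F_1,F_2)=n-r$.*

*Proof.* In (a), $G$ is not a factor, since $\operatorname{rk}G=n-2$ and $r(G)=n-1$. If $G$ is a factor in (b), the remaining factor has rank $1$, $c_1=0$ and $\chi=0$, so it is some $I_y$.

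Assume now that $G$ is not a factor and that the sheaf is not simple. Each factor $F'$ has $\chi(G,F')\le0$, and by (5) these numbers sum to $0$. So $\operatorname{rk}F'=r(F')$. This rank lies between $1$ and $n-2$, so $R(F')\notin\mathbb Z\eta$.

Suppose a factor $F'$, with invariants $R,r,\sigma$, has $\sigma-r\le1$. Since $\chi(F',F')\le1$, formula (4) gives
$$-R^2\le1+r(\sigma-r)\le\sigma .$$
Lemma 3 then gives $\sigma=-R^2=r+1$, and so $\chi(F',F')=1$. Thus every factor has $\sigma-r\ge1$.

The quantity $\sigma-r$ is additive. It equals $1$ in (a), which proves (a). It equals $2$ in (b), so there are exactly two factors, each with $\sigma-r=1$. Their coefficients $t$ sum to $-1$. Let $F_1$ be the factor with $t\ge0$. Lemma 3 shows that $R(F_1)$ lifts a class in $\mathcal W_r$. The dimensions follow from (4). ∎

**Lemma 7.** *Let $D,D'\in\Omega$ be rational, and let $F\in\mathcal A_D$ satisfy $D'\cdot c_1(F)=0$. The points of $[D,D']$ at which $F$ is slope-semistable form a closed interval with rational endpoints. This interval contains a neighbourhood of $D$ in $[D,D']$ if and only if $D'\cdot c_1(F')\le0$ for all subobjects $F'\subset F$ in $\mathcal A_D$.*

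*Proof.* Apply Grothendieck's lemma [HL, Lemma 1.7.9] at $D$ and at $D'$. It shows that the saturated subsheaves of nonnegative degree somewhere on the segment have only finitely many first Chern classes. This proves the first claim. It also shows that near $D$ only saturated subsheaves $F'$ with $D\cdot c_1(F')=0$ matter.

It remains to replace such an $F'$ by a subobject with the same $c_1$. The quotient $F/F'$ is torsion-free and slope-semistable of degree $0$. So any nonzero section spans a saturated copy of $\mathcal O$ in it. Replace $F'$ by the preimage of this copy, and repeat until $H^0(F/F')=0$. Then $H^*(F')=0$, so $F'\in\mathcal A_D$. ∎

The first Chern classes of $G$ and $I_y$ are orthogonal to $\Omega$. So Lemmas 6 and 7 show that semistability in class $v$ is constant on each chamber $\mathcal C$, and that it persists at rational points of $\overline{\mathcal C}\cap\Omega$. Write $M_{\mathcal C}$ for the corresponding moduli space.

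Call the wall $c^\perp$ *active* if a pair $F_1,F_2$ as in Lemma 6(b) exists at some rational point of $c^\perp\cap\Omega$. By Lemmas 6(a) and 7, the same sheaves are then simple at every such point. They are unique: two simple objects of the same class have $\chi(F_i,F_i')=1$, hence are isomorphic. The wall determines $c$, since $c$ is primitive, and $c$ determines $r$, since $r\equiv\delta \pmod{n-1}$. We show in §6 that all walls are active.

**Proposition 8.** *Each $M_{\mathcal C}$ is smooth of pure dimension $n$, if nonempty. Suppose $\mathcal C_+$ and $\mathcal C_-$ are adjacent along the wall of $c\in\mathcal W_r$, with $c$ positive on $\mathcal C_+$. If the wall is inactive, then $M_{\mathcal C_+}=M_{\mathcal C_-}$. If it is active, then $M_{\mathcal C_+}\dashrightarrow M_{\mathcal C_-}$ is the standard flip of $\mathbb P\operatorname{Ext}^1(F_2,F_1)\cong\mathbb P^r$.*

*Proof.* Since $\operatorname{Ext}^2$ vanishes, the semistable locus of the relevant Quot scheme is smooth. Luna's slice theorem then identifies the moduli problem, étale locally over the moduli space near a polystable $V$, with $\operatorname{Ext}^1(V,V)$ modulo $\operatorname{Aut}V$ [HL, Chapter 4].

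At a stable sheaf the local model is $\mathbb C^n$. At $G\oplus I_y$, formula (3) shows that it is $\mathbb C^2\times(\mathbb C\oplus\mathbb C^{n-2})/\!/\mathbb G_m$, with weights $1$ and $-1$. This is again $\mathbb C^n$.

Let $D$ be a rational point of the common facet lying on no other wall. There are morphisms $M_{\mathcal C_\pm}\to M(D)$. By Lemmas 6 and 7, they are isomorphisms away from the point $[F_1\oplus F_2]$, if that point exists.

Near that point the local model is $A\oplus B$ with weights $1$ and $-1$, where $A=\operatorname{Ext}^1(F_2,F_1)$ and $B=\operatorname{Ext}^1(F_1,F_2)$. The fibre over the point is $A\cup B$. Its two components parametrise the sheaves with subobject $F_1$ and those with subobject $F_2$. By Lemma 7, passing to $\mathcal C_+$ removes exactly $B$, and passing to $\mathcal C_-$ removes exactly $A$. The two quotients are the total spaces of $\mathcal O(-1)\otimes B$ over $\mathbb PA$ and of $\mathcal O(-1)\otimes A$ over $\mathbb PB$. This is the standard flip. ∎

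## 4. The blow-up as a moduli space

Let $Q$ be the pull-back to $X_0$ of the tautological quotient bundle $\mathbb C^{n+1}\otimes\mathcal O/\mathcal O(-1)$. On $X_0\times S$, consider the composite
$$\mathcal O_S(-H)\to\mathbb C^{n+1}\otimes\mathcal O\to Q.$$
It vanishes at $(x,y)$ exactly when $x$ and $y$ have the same image in $\mathbb P^n$.

Let $\ell_i\subset S$ be the exceptional curve over $p_i$. Along $E_i\times S$, the composite factors through a line subbundle $\mathcal O_S(-H+\ell_i)\subset Q_{p_i}\otimes\mathcal O_S$. Let $N_i$ be the quotient bundle. The elementary modification
$$\mathcal Q=\ker\Big(Q\to\bigoplus_i\mathcal O_{E_i}\boxtimes N_i\Big)$$
is locally free, and the composite lifts to $\theta:\mathcal O_S(-H)\to\mathcal Q$. Define $\mathcal V=\operatorname{coker}\theta\otimes\mathcal O_S(-f)$. In $K$-theory,
$$[\mathcal V]=Q\boxtimes\mathcal O(-f)-\mathcal O\boxtimes\mathcal O(-H-f)-\sum_i\mathcal O_{E_i}\boxtimes N_i(-f).\tag{6}$$

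**Lemma 9.** *$\mathcal V$ is a flat family of torsion-free sheaves of class $v$ with no cohomology. Each $\mathcal V_x$ is slope-semistable for every positive combination of $H,H-E_1,\dots,H-E_s$.*

*Proof.* For $x\in E_i$ there is an exact sequence
$$0\to N_i\to\mathcal Q_x\to\mathcal O(-H+\ell_i)\to0 .$$
Use affine coordinates centred at $p_i$. Locally the maps from $X_0$ and $S$ to $\mathbb C^n$ are $a\xi$ and $b\zeta$. Here $a$ and $b$ are equations of $E_i$ and $\ell_i$, and $\xi,\zeta$ are nowhere vanishing vectors. Then $\mathcal Q=\mathcal O\zeta+a\mathcal O^n$ and $\theta=b\zeta-a\xi$. For $x\in E_i$ and $y\in\ell_i$ this gives
$$\theta_x(y)=-\xi\bmod\zeta\ \in N_i|_y.\tag{7}$$
So every $\theta_x$ vanishes at no more than one point. Hence $\mathcal V$ is flat with torsion-free fibres.

The sheaves $\mathcal O(-f)$, $\mathcal O(-H-f)$ and $\mathcal O(-H-f+\ell_i)$ have no cohomology. So neither does $N_i(-f)$, nor $\mathcal V_x$.

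Let $B$ be a general member of $|H|$ or of $|H-\ell_j|$. It is a rational normal curve of degree $n-1$ in a hyperplane $\Pi$. We claim that $\mathcal V_x|_B$ is trivial.

If $\Pi$ misses the image of $x$, then
$$\operatorname{coker}\theta_x|_B=\operatorname{coker}\big(\mathcal O_{\mathbb P^1}(1-n)\to\mathcal O^n\big)=\mathcal O(1)^{n-1}.$$
Otherwise $x\in E_j$, and $\Pi$ passes through $p_j$ but does not contain the direction $\xi$. The projection of $B$ from $p_j$ is a rational normal curve of degree $n-2$. So $\Pi$ defines a subbundle $\mathcal O(1)^{n-2}\subset N_j|_B$. By (7), it remains a subbundle of $\operatorname{coker}\theta_x|_B$, which has degree $n-1$. So this cokernel is again $\mathcal O(1)^{n-1}$. Since $f\cdot B=1$, the claim follows.

These linear systems are free. So every subsheaf of $\mathcal V_x$ has nonpositive degree on $H$ and on each $H-E_j$. ∎

No wall contains $H$. Fix a general rational positive combination $D_0$ of $H,H-E_1,\dots,H-E_s$ that is close to $H$. Then $D_0$ is ample on $X_0$ and lies in a chamber $\mathcal C_0$. By Lemma 1(a), all classes in all the $\mathcal W_r$ are positive on $\mathcal C_0$.

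We use the determinant line bundle $\mathcal L_1$ of [HL, Theorems 8.1.5 and 8.1.11]. It is nef on $M(D)$, because $\mathcal L_0\otimes\mathcal L_1^m$ is ample for $m\gg0$. A positive multiple $\lambda_D$ of $\mathcal L_1$ has the following property. For a family of semistable sheaves with $K$-theory class $\sum A_j\boxtimes F_j$, the pull-back of $\lambda_D$ to the base is
$$-\sum_j\big(D\cdot c_1(F_j)\big)\,c_1(A_j).\tag{8}$$
For the class (6), this expression equals $dH-\sum m_iE_i=D$.

We also need a Chern class formula. For a sheaf $F$ on $S$, (6) gives the following identity on $X_0$:
$$c\big(-R\mathrm{Hom}(F,\mathcal V)\big)=(1-H)^{\chi(F,\mathcal O(-f))}\prod_i(1-E_i)^{-\chi(F,N_i(-f))}.\tag{9}$$

**Theorem 10.** *The family $\mathcal V$ induces an isomorphism $X_0\cong M_{\mathcal C_0}$. Every $M_{\mathcal C}$ is a smooth projective small modification of $X_0$ on which all classes in $\mathcal C$ are ample. In Proposition 8, the lines of the flipping $\mathbb P^r$ have class $c$.*

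*Proof.* The classifying map $\varphi:X_0\to M_{\mathcal C_0}$ pulls $\lambda_{D_0}$ back to the ample class $D_0$, so it is finite. The strictly semistable locus has dimension $2<n$, so the general $\mathcal V_x$ is stable. A general $\mathcal V_x$ determines $x$: the kernel of the evaluation map of $\mathcal V_x(f)$ is $\mathcal O(-H)\to Q_x\otimes\mathcal O$, which recovers $\mathbb C^{n+1}\to Q_x$. Hence $\varphi$ is finite and birational onto a component of a smooth variety, so it is an isomorphism onto that component.

For connectedness we use an argument of Mukai (compare [HL, §6.1]). Another component would contain a stable sheaf $V$. Then $\operatorname{Hom}(V,\mathcal V_x)=\operatorname{Ext}^2(V,\mathcal V_x)=0$ for all $x$, so $-R\mathrm{Hom}(V,\mathcal V)$ is the class of a vector bundle of rank $n-1$. By (4) and (9), its total Chern class is $(1-H)^{-1}\prod(1-E_i)^{n-1}$. This has $c_n=1$, a contradiction.

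By Proposition 8, each $M_{\mathcal C}$ is now obtained from $X_0$ by finitely many standard flips. Outside codimension two, the map $X_0\dashrightarrow M_{\mathcal C}$ is $x\mapsto[\mathcal V_x]$. So for rational $D\in\mathcal C$, the strict transform of $D$ is the nef class $\lambda_D$. Since $\mathcal C$ is open, it consists of ample classes.

The universal extension on $\mathbb P\operatorname{Ext}^1(F_2,F_1)$ has class $\mathcal O(1)\boxtimes F_1+\mathcal O\boxtimes F_2$. By (8), each $D\in\mathcal C_+$ has degree $D\cdot c$ on a line. ∎

Let $D\in\mathcal M$ be rational. The segment $[D_0,D)$ lies in $\Omega$. It crosses exactly the walls with $D\cdot c<0$, and there are finitely many of them by Lemma 1(a). For general $D_0$ it crosses them one at a time.

The active walls among them give flips $X_0=Y_0\dashrightarrow\dots\dashrightarrow Y_N$, with flipping loci $Z_j\subset Y_j$. Let $U_j$ be the open set untouched by the first $j$ flips, regarded as a subset of both $X_0$ and $Y_j$. Then $X_0\setminus U_N$ is the union of the sets $Z_j\cap U_j$.

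**Lemma 11.** *Suppose $N>0$, and let $r=\max\dim Z_j$. Then some $Z_j$ of dimension $r$ meets $U_j$.*

*Proof.* Otherwise $\dim(X_0\setminus U_N)<r$, so $U_N$ contains a general linear subspace $\mathbb P^{n-r}$. Consider a flip of dimension $r$ in the sequence. Let $F_1$ be its sheaf, and let $t\ge0$ be the coefficient of $H$ in $R(F_1)$.

For $x\in U_N$, the sheaf $\mathcal V_x$ is semistable at this wall-crossing and does not have $F_1$ as a factor. So $\operatorname{Hom}(F_1,\mathcal V_x)=\operatorname{Ext}^2(F_1,\mathcal V_x)=0$. By (3),
$$\chi(F_1,v)=-(n-1-r),\qquad\chi(F_1,\mathcal O(-f))=-(t+1).$$
By (9), we obtain a bundle of rank $n-1-r$ on $\mathbb P^{n-r}$ with total Chern class $(1-H)^{-t-1}$. Its class $c_{n-r}$ is nonzero, a contradiction. ∎

## 5. Vanishing

**Lemma 12.** *There is an effective divisor $\Delta\sim-K_{X_0}$ such that $(X_0,\Delta)$ is log canonical.*

*Proof.* Let $\Sigma_k\subset\mathbb P^n$ be the variety swept out by the $k$-planes spanned by $k+1$ points of $C$. We use three known facts.

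- If $n=2k+2$, then $\Sigma_k$ is a hypersurface of degree $n+1$ [Fi].
- If $n=2k+3$, then $\Sigma_k$ is a complete intersection of two hypersurfaces of degree $k+2$ [Fi].
- In both cases $\Sigma_k$ is normal and log canonical [ENP, Theorem 1.1].

In the even case put $\Delta'=\Sigma_k$. In the odd case put $\Delta'=T_1+T_2$, where $T_1,T_2$ are general members of the pencil defining $\Sigma_k$. These are smooth outside $\operatorname{Sing}\Sigma_k$, hence normal. By inversion of adjunction [Ka], applied once or twice, $(\mathbb P^n,\Delta')$ is log canonical. It remains to show that $\operatorname{mult}_p\Delta'\ge n-1$ for $p\in C$, since then the crepant pull-back $\Delta$ is effective.

In the even case, the tangent cone of $\Sigma_k$ at $p$ contains the join of the tangent line $T_pC$ with $\Sigma_{k-1}$. To see this, take a local parametrisation $p(\tau)$ of $C$ and consider the arcs $p(\lambda\tau)+\tau q$ with $q\in\Sigma_{k-1}$. This join is a cone over the variety $\Sigma_{k-1}$ of an elliptic normal curve of degree $n-1$. So it is a hypersurface of degree $n-1$.

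In the odd case, $\Sigma_k$ contains the lines joining any point of $\Sigma_{k-1}$ to the nondegenerate curve $C$. So the partial derivatives of a form vanishing on $\Sigma_k$ vanish on $\Sigma_{k-1}$. By induction, each $T_i$ has multiplicity at least $k+1=(n-1)/2$ along $C$. ∎

**Proposition 13.** *Every integral $D\in\mathcal M\cap\overline{\mathcal C}$ is semiample on $M_{\mathcal C}$ and has no higher cohomology there.*

*Proof.* Across a wall containing $D$, the two pull-backs of $D$ to the common blow-up agree. So we may choose any chamber whose closure contains $D$. Choose one whose closure also contains $D-\varepsilon K\in\Omega$, for a small rational $\varepsilon>0$. On $Y=M_{\mathcal C}$, the class $D$ is nef, and $D-\varepsilon K_Y$ is nef and big.

Let $\Delta_Y$ be the strict transform of $\Delta$. Since $K_{X_0}+\Delta\sim0$ and the modification is small, $(Y,\Delta_Y)$ is crepant to $(X_0,\Delta)$, hence log canonical. As $Y$ is smooth, $(Y,(1-\varepsilon)\Delta_Y)$ is klt. Moreover,
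$$D-\big(K_Y+(1-\varepsilon)\Delta_Y\big)\equiv D-\varepsilon K_Y .$$
Now apply Kawamata–Viehweg vanishing and the basepoint-free theorem. ∎

## 6. Proof of Theorem A

**Deforming the flips.** Let $T\subset(\mathbb P^n)^s$ be a small polydisc around $(p_1,\dots,p_s)$, and let $\mathcal X\to T$ be the family of blow-ups. Any finite sequence of the flips above extends over $T$, after shrinking $T$.

Indeed, the normal bundle $\mathcal O(-1)^{n-r}$ of a flipping locus has $H^0=H^1=0$. By Kodaira's stability theorem, the locus extends uniquely over $T$. By rigidity it remains a $\mathbb P^r$ with the same normal bundle. Blow it up, and contract the other ruling by the Fujiki–Nakano criterion. The result is again a smooth proper family, and we continue with the next flip. All divisor classes extend by strict transform.

Ampleness is an open condition. So the nearby fibres are projective, and any given finite set of rational classes in the final chamber $\mathcal C$ remains ample. The polydisc contains very general configurations. Thus any two rational classes in $\mathcal C$ are ample on a common smooth small modification of $X$.

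A small modification is determined by any one of its ample classes. So we obtain a single model $Y_{\mathcal C}$ with $\mathcal C\subset\mathrm{Amp}(Y_{\mathcal C})$. Adjacent models are equal across an inactive wall, and are related by the stated flip across an active wall.

**Part (3).** Vanishing of higher cohomology is an open condition. In its presence, global generation is also open. So (3) follows from Proposition 13.

**All walls are active.** A wall is inactive exactly when its general point in $\Omega$ is ample on some small modification of $X$. This property is $W$-invariant, so it suffices to treat $c_I$ with $|I|\le n-1$.

The hyperplane $c_I^\perp$ is spanned by the classes
$$H-\sum_{i\in I\setminus\{j\}}E_i\qquad\text{and}\qquad H-\sum_{i\in I\setminus\{j\}}E_i-E_k\qquad(j\in I,\ k\notin I).$$
Each has a member that does not contain $L_I$. Take positive combinations in which the classes of the second kind have small coefficients. These fill an open subset of $c_I^\perp\cap\Omega$, and at its rational points $L_I$ is not in the stable base locus.

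On the other hand, $L_I$ is in the stable base locus whenever $D\cdot c_I<0$. Classes that are ample on the same small modification have the same stable base locus on $X$. So the wall is active.

**Part (1).** We have shown that $\mathcal M\subset\overline{\mathrm{Mov}}(X)$. Conversely, let $D$ be an integral class with $\operatorname{adeg}D>0$. Suppose it is either effective without fixed components, or the class of a prime divisor that is not a Weyl divisor. Then all its translates satisfy $0\le m_i\le d$. A translate with minimal $d$ is reduced, so $D\in\mathcal M$. Since $\mathcal M$ is closed in the half-space, the description of the movable cone follows.

By the divisorial Zariski decomposition [Na, Chapter III], an extremal ray of $\overline{\mathrm{Eff}}(X)$ either lies in $\overline{\mathrm{Mov}}(X)$ or is spanned by a prime divisor. If it has $\operatorname{adeg}>0$, it therefore lies in $\overline{\mathcal E}$ and is extremal there. By Lemma 2, it lies in the closure of the set of rays of Weyl divisors. Weyl divisors are lattice points with $\operatorname{adeg}=1$, so their rays accumulate only on $\operatorname{adeg}=0$. This proves (1).

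**Part (2).** Local finiteness is Lemma 1(a). The open convex set $\mathrm{Amp}(Y_{\mathcal C})\cap\{\operatorname{adeg}>0\}$ contains $\mathcal C$ and lies in $\Omega$. It meets no wall, since all walls are active. So it equals $\mathcal C$.

**Part (4).** Deform the sequence of flips used in Lemma 11. Since $D$ is semiample on the last model, its stable base locus lies in $\bigcup_j(Z_j\cap U_j)$. Since $D$ is negative on the lines of each $Z_j$, it equals this union. The condition $Z_j\cap U_j\ne\emptyset$ is open in the family. So Lemma 11 gives the stated dimension. ∎

## 7. Proof of Theorem B

**Step 1: classes in $\mathcal M$.** Consider a standard flip $Y\dashrightarrow Y'$ of dimension $r$, with $k=-D\cdot c>0$. On the common blow-up, the pull-back of $D$ from $Y'$ is the pull-back from $Y$ minus $k$ times the exceptional divisor $\mathbb P^r\times\mathbb P^{n-r-1}$. Hence
$$\begin{aligned}\chi(Y',D)-\chi(Y,D)&=-\sum_{j=0}^{k-1}\chi\big(\mathcal O(j-k,j)\big)\\&=(-1)^{r+1}\sum_{j=0}^{k-1}\binom{k-j-1}{r}\binom{n-r-1+j}{n-r-1}\\&=(-1)^{r+1}\binom{n-r-1+k}{n}.\end{aligned}$$
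Sum this over the walls crossed by $[D_0,D)$. The classes in $\mathcal W_{n-1}\subset We_1$ contribute nothing to $\operatorname{wdim}D$, since $D$ is nonnegative on them. By Theorem A(3),
$$h^0(X,D)=\chi(Y_{\mathcal C},D)=\operatorname{wdim}D .$$

**Step 2: Cremona invariance.** Let $D'=\mathrm{Cr}_\Gamma D$, and suppose that the degrees $d,d'$ are nonnegative. We show that $\operatorname{wdim}D=\operatorname{wdim}D'$.

Let $P(x)=(x+1)\cdots(x+n)/n!$. For $I\subset\Gamma$, put $x_I=d-\sum_I(d-m_i+1)$. Note that $x_\Gamma=-d'-n-1<0$. By Corollary 4(b), we only need to compare the sum
$$\sum_{I\subset\Gamma,\ x_I\ge0}(-1)^{|I|}P(x_I)$$
with the same sum for $D'$.

We have $x'_I=-n-1-x_{\Gamma\setminus I}$ and $P(-n-1-x)=(-1)^nP(x)$. Also $P$ vanishes at $-1,\dots,-n$. So the sum for $D'$ equals $-\sum_{x_I<0}(-1)^{|I|}P(x_I)$. The two sums agree because $\sum_{I\subset\Gamma}(-1)^{|I|}P(x_I)=0$, being an $(n+1)$-st difference of a polynomial of degree $n$.

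**Step 3: removing a fixed exceptional divisor.** Suppose that $m_i<0$, and that $D$ and $D+m_iE_i$ both lie in $\overline{\mathcal E}$. They have the same $h^0$. We show that they have the same Weyl expected dimension.

Classes $c\in\mathcal W_r$ with $\mu_i=0$ contribute equally to both. Suppose $\mu_i>0$, and put $c'=c+\mu_ie_i$. Then $c'-\mu_ie_{s+1}$ belongs to $\mathcal W_r$ for $s+1$ points, and $W$ does not change its last coefficient. By Corollary 4(a), all $W$-translates of $c'$ have nonnegative coefficients $\mu_j$.

Hence $c'$ is nonnegative on all Weyl divisors, and therefore on $\overline{\mathcal E}$ by Lemma 2. It follows that $c$ is nonnegative on both $D$ and $D+m_iE_i$. So it contributes to neither.

**Step 4: reduction.** Given an integral $D\in\mathcal E$, repeat the following two operations. Replace each negative $m_i$ by $0$. Then apply a reflection that lowers $d$, if there is one.

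Both operations preserve $\mathcal E$. For the first, this is because every generator of $\mathcal E$ other than $E_i$ has $m_i\ge0$. Nonzero classes in $\mathcal E$ have $\operatorname{adeg}>0$, $d\ge0$ and $m_i\le d$. So the process ends at $0$ or at a reduced class in $\mathcal M$. Steps 1–3 now prove the formula, and also the finiteness of the sum.

**Step 5: the case $s(n-1)\le(n+1)^2$.** Apply the same process to any effective $D$. It ends at a reduced class, and averaging over $\Gamma$ gives
$$\sum m_i\le\frac{s(n-1)d}{n+1}\le(n+1)d .$$
For a nonzero class, equality throughout forces $(n,s)=(3,8)$ or $(5,9)$. The class is then $m\Theta$, where $\Theta=-K/2\in\overline{\mathcal M}$. In every case, reading the process backwards shows that all its classes lie in $\overline{\mathcal E}$. So it remains only to treat $m\Theta$.

*The expected dimension is $m+1$.* For $n=3$ we get $\binom{2m+3}3-8\binom{m+2}3=m+1$.

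For $n=5$ we have $\Theta\cdot c=r-2$ on $\mathcal W_r$, so only $\mathcal W_1$ contributes. Its classes satisfy $\sum\mu_i=2+6t$ and $\sum\mu_i^2=2+2t+4t^2$. Cauchy–Schwarz gives $t\le2$. The value $t=2$ is impossible, since nine integers with sum $14$ have sum of squares at least $24$. This leaves the $36$ lines and the $9$ rational normal quintics. Thus
$$\operatorname{wdim}(m\Theta)=\binom{3m+5}5-9\binom{2m+4}5+45\binom{m+3}5=m+1 .$$

*The actual dimension is $m+1$.* Counting conditions gives $h^0(\Theta)\ge2$, so $h^0(m\Theta)\ge m+1$. For the upper bound we specialise to $X_0$. Write $n=2k+3$, so that $\Theta=(k+2)H-(k+1)\sum E_i$. The normal bundle $N$ of $C$ in $\mathbb P^n$ is semistable [EL], of slope $s$.

A section of $m\Theta$ with multiplicity $j<(k+1)m$ along $C$ would give a nonzero section of
$$\operatorname{Sym}^jN^\vee\otimes\mathcal O_C\Big((k+2)mH-\big((k+1)m-j\big)\sum p_i\Big).$$
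This bundle is semistable of degree $0$, and it has no sections because the $p_i$ are very general. So every section has multiplicity at least $(k+1)m$ along $C$.

It follows that every section has multiplicity at least $m$ along $\Sigma_k$. For $k=1$ this uses the bound $2m+2m-3m$ along each secant line. Since $\Sigma_k$ is an integral complete intersection, the powers of its ideal are primary. So the section is a form of degree $m$ in the two equations of $\Sigma_k$. Thus $h^0(m\Theta)\le m+1$. ∎

## 8. Proofs of the corollaries

*Proof of Corollary C.* Let $D=dH-m\sum E_i$. The hypotheses give $(n+1)m\le(n-1)d$ and $(n+3)m\le nd$. In particular, $D$ is reduced. For $c\in\mathcal W_r$ with $t\ge1$,
$$D\cdot c=r(d-m)+t\big((n-1)d-(n+1)m\big)-m\ge nd-(n+3)m\ge0 .$$
So only the classes $c_I$ contribute to $\operatorname{wdim}D$, and Theorem B gives the formula. By semicontinuity, it holds for general points. ∎

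*Proof of Corollary D.* By Step 5 and Theorem A, $\overline{\mathrm{Mov}}(X^5_9)=\overline{\mathcal M}$. Since $\mathcal M\subset\overline{\mathcal P}$ and $\langle\Theta,\Theta\rangle=0$, this cone equals $\mathcal M\cup\mathbb R_{\ge0}\Theta$. Also $\mathcal U$ is the whole half-space $\operatorname{adeg}>0$.

Let $O=We_1\cup W(h-e_1)\cup\mathcal W_3$. On each of these three sets, $\Theta\cdot c$ is a positive constant and $\langle c,c\rangle$ is constant. Suppose $\operatorname{adeg}D>0$. Then $D$ and $\Theta$ span a hyperbolic plane with negative definite orthogonal complement. Decomposing $c$ accordingly shows that
$$\text{for each }N,\text{ only finitely many }c\in O\text{ satisfy }D\cdot c\le N.\tag{10}$$

By Theorem A(4) and (10), $D+b\Theta\in\mathcal D_2$ for $b\gg0$. So the images of $\mathcal D_1$ and $\mathcal D_2$ in $N^1(X)_{\mathbb R}/\mathbb R\Theta$ both equal $\{\operatorname{adeg}>0\}\cup\{0\}$. This set is not closed, so neither cone is polyhedral.

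The cone $\mathcal D_3$ is cut out by the inequalities from $O$ inside
$$\Pi=\{D:\operatorname{adeg}D\ge0,\ D\cdot c\ge0\text{ for all }c\in\mathcal W_2\}.$$
Here $W$ is the affine Weyl group of type $E_8$, with null root $\Theta$. Moreover $c_{\{1,2,3\}}=\Theta/2-(H-E_4-\dots-E_9)$. So the orbit of this class consists of the classes $\beta+(j+\frac12)\Theta$, where $\beta$ is one of the $240$ roots of $E_8$ and $j\in\mathbb Z$.

For each $\beta$, only the smallest $j$ that gives a class in $\mathcal W_2$ is needed to define $\Pi$. Thus $\Pi$ is rational polyhedral, and it meets $\{\operatorname{adeg}=0\}$ in $\mathbb R\Theta$. Write
$$\Pi=\mathbb R\Theta+\sum_{j=1}^N\mathbb R_{\ge0}D_j,$$
with rational $D_j$ such that $\operatorname{adeg}D_j>0$ and $D_j\cdot e_1=0$.

The inequality from $e_1$ forces the coefficient of $\Theta$ to be nonnegative. By (10), all but finitely many $c\in O$ are nonnegative on every $D_j$, and their inequalities are therefore redundant. So $\mathcal D_3$ is rational polyhedral. ∎
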